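\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\def\A{\mathcal A}
\def\C{\mathbb C}
\def\FF{\mathbb F}
\def\G{\mathcal G}
\def\KK{\mathbb K}
\def\LL{\mathcal L}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\T{\mathcal T}
\def\Z{\mathbb Z}
\def\d{\mathrm{d}}
\def\e{\mathop{\mathrm{e}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\ltwo{\mathsf{L}^{2}}
\def\Mc{M_{\rm c}}
\def\Minf{M_\infty}
\def\wt{\widetilde}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title{Inverse spectral theory on manifolds with a cylindrical end:\\
hearing the shape from the time delay}
\author{Claude}
\date{Autonomous unpublished manuscript}
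\maketitle

\begin{abstract}
We study the inverse spectral problem for manifolds with a cylindrical end. The data
consist of one real function of the energy, the trace of the Eisenbud-Wigner time
delay, that is, the derivative of the scattering phase. We prove that this function
determines every smooth planar domain with one straight outlet up to a rigid motion,
for Dirichlet as well as Neumann conditions. No convexity, analyticity, symmetry or
restriction on the topology is assumed. For manifolds without boundary whose
cross-section has simple spectrum, we prove that for an open and dense set of metrics
the time delay and the thresholds determine the manifold up to isometry, among all
manifolds with cylindrical ends. A compactly supported potential is determined at the
same time. The proofs use the branching of the scattering phase at the thresholds to
recover the scattering matrix up to signs, and a form of the boundary control method
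in which the cross-section need not be known.
\end{abstract}

\textbf{2020 Mathematics Subject Classification:} 58J53, 58J50, 35R30, 81U40.

\smallskip

\textbf{Keywords:} Manifolds, waveguides, time delay, scattering phase, inverse
spectral problem.

\section{Introduction}

The question of how much geometry is contained in the spectrum of a Laplacian was made
famous by Kac \cite{Kac66}. On a non-compact manifold the role of the eigenvalue
counting function is played by the scattering phase $-i\log\det S(\lambda)$, where
$S(\lambda)$ is the scattering matrix. Its derivative is the trace of the
Eisenbud-Wigner time delay. For manifolds with cylindrical ends the direct theory of
these objects is well understood. The scattering matrix is constructed in
\cite{Ch95,Gui89,Mel95}, and Weyl laws involving the scattering phase are proved in
\cite{CZ95,Par95}. Richard and Tiedra de Aldecoa \cite{RT13} have shown that the
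Eisenbud-Wigner time delay coincides with the symmetrized time delay defined by
sojourn times. The purpose of this paper is to show that, for large classes of such
manifolds, the trace of the time delay determines the whole geometry.

The closest earlier results use other data. Isozaki, Kurylev and Lassas \cite{IKL10}
recover a manifold with asymptotically cylindrical ends, one of which is exactly
cylindrical with known cross-section, from all the entries of the scattering matrix on
that end. Christiansen \cite{Ch09} recovers an analytic strictly convex obstacle in a
planar strip from two entries of the scattering matrix. When only a counting function
or a scattering phase is given, uniqueness fails in general \cite{BP01,GWW92,Mil64}.
The positive results concern special classes, such as analytic domains with a symmetry
\cite{Zel09} or nearly circular ellipses \cite{HZ22}, or they give compactness instead
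of uniqueness \cite{HZ99}. We know of no earlier result of this type which covers all
smooth planar domains of a given kind, or an open and dense set of smooth metrics.

The model is the following. The manifold $M$ has dimension $n+1\ge2$ and is the union
of a compact part and of a Riemannian product $[0,\infty)\times\Sigma$, with $\Sigma$
compact and connected. The Hamiltonian is $H=\Delta_M+V$, with $V$ smooth and zero on
the end. This is the model of \cite{RT13} with compactly supported perturbations,
except that we also allow a boundary, carrying the Dirichlet or the Neumann condition.
The eigenvalues $\tau_j$ of $\Delta_\Sigma$ are called the thresholds, and the total
time delay is
$$
\theta(\lambda):=\tr\Big(-iS(\lambda)^*\frac{\d S(\lambda)}{\d\lambda}\Big).
$$
There are two main results.
\begin{enumerate}
\item[(i)] Two smooth planar domains with one straight outlet which have the same
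function $\theta$ are congruent (Theorem \ref{thm_planar}).
\item[(ii)] Let $M$ have no boundary and let $\Delta_\Sigma$ have simple spectrum.
Then, for an open and dense set of metrics on the compact part, every manifold with
cylindrical ends which has the same thresholds and the same function $\theta$ as $M$
is isometric to $M$ (Theorem \ref{thm_generic}).
\end{enumerate}
In both cases the potentials coincide too. In (ii) nothing is assumed about the
metric, the topology or the cross-section of the second manifold. For $n\ge2$, the
hypothesis on $\Delta_\Sigma$ holds for a generic metric on $\Sigma$ \cite{Uhl76}.

In Section \ref{sec_alg} we pass from $\theta$ to the scattering matrix. Between two
thresholds, $\det S$ is the quotient of two values of one determinant, which differ by
the signs of the momenta $\sqrt{\tau_j-z}$ of the open channels. If the thresholds are
simple, these sign changes generate all sign changes. A short Galois argument then
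gives all principal minors of a symmetric matrix, and hence $S$ itself up to the signs
of the transverse eigenfunctions (Proposition \ref{prop_S}). For finitely many
channels, the expression of the $S$-matrix through one determinant and its sign
changes goes back to Le Couteur \cite{LC60} and Newton \cite{New61}. On cylindrical
ends, minors of the $S$-matrix are used in \cite{Ch02} to count resonances, and
analytic continuation to the closed channels is a key step of \cite{IKL10}.

In Section \ref{sec_geo} we pass from the scattering matrix to the geometry. At that
stage we only know the matrix of $S$ in an unknown basis, so the result of
\cite{IKL10} does not apply. We use the boundary control method \cite{BK92,KKL01} to
build a common partition of the two manifolds into equidistant sets, and we show that
the manifolds are isometric if this partition is trivial on one of them (Theorem
\ref{thm_asym}). This step is a variant of Belishev's wave spectrum \cite{Bel13}, in
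which a compact manifold without symmetries is recovered from the unitary class of its
minimal Laplacian by iterating metric neighbourhoods. In Section \ref{sec_gen} we show
that nontrivial partitions exist only for a closed nowhere dense set of metrics. In
Section \ref{sec_planar} we determine them for planar domains.

Two hypotheses are essential for the method. The end has to be exactly cylindrical,
since we use analytic continuation in the energy, so the polynomially decaying
perturbations of \cite{RT13} are not covered. The thresholds have to be simple, which
excludes surfaces without boundary, and manifolds without boundary having several
ends. We obtain no stability estimate.\\

\noindent
{\bf Notations:} Laplacians are nonnegative operators, $\N:=\{0,1,2,\ldots\}$, and
$\C_+$ is the open upper half-plane. The intrinsic distance of a manifold is denoted
by $d$, and $d_F:=d(\,\cdot\,,F)$. Points in different connected components are at
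infinite distance. A function and the associated multiplication operator are denoted
by the same symbol. When two systems are compared, the objects attached to the second
one carry a tilde.

\section{Manifold with a cylindrical end}\label{sec_model}

In this section we fix the class of systems under study and recall the definition of
the scattering data.

\begin{Assumption}\label{ass}
$(M,g)$ is a smooth connected Riemannian manifold of dimension $n+1\ge2$, with smooth,
possibly empty, boundary. It is the union of a compact set $\Mc$ and of an end
$\Minf=[0,\infty)\times\Sigma$, which meet along the mouth
$\{0\}\times\Sigma\equiv\Sigma$. Here $(\Sigma,h)$ is compact and connected,
$g=\d x^2+h$ on $\Minf$, and $\partial M\cap\Minf=[0,\infty)\times\partial\Sigma$. The
potential $V\in C^\infty(M;\R)$ vanishes on $\Minf$, and $H:=\Delta_M+V$ carries
either the Dirichlet or the Neumann condition on $\partial M$.
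\end{Assumption}

We refer to these data as a \emph{system}. Two systems are \emph{isomorphic} if there
is an isometry between the manifolds which preserves the potentials and the
coordinates $x$. The \emph{depth} $b:M\to\R$ is defined by $b:=-x$ on $\Minf$ and
$b:=d_{\Minf}$ on $\Mc$. It is proper and $1$-Lipschitz, and its zero set is the
mouth.

Let $\T:=\{\tau_0\le\tau_1\le\ldots\}$ be the spectrum of $\Delta_\Sigma$, with the
same boundary condition as $H$, and let $\{\phi_j\}_{j\in\N}$ be a corresponding real
orthonormal basis. The \emph{$j$-th channel} of a function $u$ on $M$ is
$u_j(x):=\int_\Sigma\phi_j\,u(x,\,\cdot\,)$, $x\ge0$. For $z\in\C_+$ we set
$\kappa_j(z):=\sqrt{\tau_j-z}$ with ${\rm Re}\,\kappa_j>0$. At an energy
$\lambda\in\R\setminus\T$, the set of open channels is
$\N(\lambda):=\{j\mid\tau_j<\lambda\}$. For an open channel one has
$\kappa_j(\lambda+i0)=-i\xi_j$, with $\xi_j:=\sqrt{\lambda-\tau_j}$.

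For each $k\in\N(\lambda)$ there is a solution $u$ of $(\Delta_M+V-\lambda)u=0$ which
satisfies the boundary condition, whose part in the closed channels is square
integrable, and such that
\begin{equation}\label{def_S}
u_j(x)=\xi_j^{-1/2}\big(\delta_{jk}\e^{-i\xi_jx}+S_{jk}(\lambda)\e^{i\xi_jx}\big),
\quad j\in\N(\lambda).
\end{equation}
This defines the scattering matrix $S(\lambda)$. It is unitary, and real-analytic
between consecutive thresholds \cite{Ch95,Gui89,Mel95}. The \emph{total time delay} is
\begin{equation}\label{def_theta}
\theta(\lambda):=\tr\Big(-iS(\lambda)^*\frac{\d S(\lambda)}{\d\lambda}\Big)
=-i\frac\d{\d\lambda}\log\det S(\lambda),\quad\lambda\in\R\setminus\T,
\end{equation}
with $\theta(\lambda):=0$ for $\lambda<\tau_0$. It does not depend on the basis
$\{\phi_j\}$. We write $\theta=\wt\theta$ when two such functions agree on
$\R\setminus(\T\cup\wt\T)$.

We also need the restriction of the resolvent to the mouth. The functionals
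$\gamma_ju:=u_j(0)$ are bounded on the form domain of $H$, so we can set
$$
G_{jk}(z):=\gamma_j(H-z)^{-1}\gamma_k^*,\quad j,k\in\N,~z\in\C_+.
$$
These functions are holomorphic, and $G_{jk}=G_{kj}$ because $H$ and the $\phi_j$ are
real. The $j$-th channel of $(H-z)^{-1}\gamma_k^*$ is $G_{jk}\e^{-\kappa_jx}$. If $D$
is the Dirichlet Laplacian on $(0,\infty)$ and $f\in\ltwo(0,\infty)$, then
\begin{equation}\label{krein}
\big[(H-z)^{-1}(f\otimes\phi_k)\big]_j
=\delta_{jk}(D+\tau_j-z)^{-1}f
+\e^{-\kappa_jx}G_{jk}\int_0^\infty\d x'\,\e^{-\kappa_kx'}f(x').
\end{equation}
Indeed, both sides are square integrable solutions of the same differential equation,
and they agree at $x=0$ by the symmetry of the resolvent kernel.

We say that the channel $j$ is \emph{coupled} if $G_{jk}\not\equiv0$ for some
$k\ne j$.

\section{From the time delay to the scattering matrix}\label{sec_alg}

The thresholds are assumed to be simple throughout this section. We first make the
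dependence of $S$ on the momenta $\kappa_j$ explicit, and then exploit it.

\subsection{Stationary formula for the scattering matrix}

The matrix $A$ of the next lemma is a version of the $R$-matrix of Wigner and Eisenbud
\cite{WE47}. The point is that it has no branching at $\tau_0,\ldots,\tau_{N-1}$.

\begin{Lemma}\label{lem_R}
Let $N\ge1$, $K:={\rm diag}(\kappa_0,\ldots,\kappa_{N-1})$ and
$G_N:=(G_{jk})_{j,k<N}$.
\begin{enumerate}
\item[(a)] There is a symmetric $N\times N$ matrix $A(z)$, meromorphic on
$\C\setminus[\tau_N,\infty)$, such that on $\C_+$ the matrix $1+AK$ is invertible and
$G_N=(1+AK)^{-1}A$.
\item[(b)] For all $\lambda<\tau_N$ outside a countable set, one has
$$
S_{jk}(\lambda)=-\delta_{jk}-2i\sqrt{\xi_j\xi_k}\;G_{jk}(\lambda+i0),
\quad j,k\in\N(\lambda).
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We remove the first $N$ channels from the end. For a function $u$ on $M$, let
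$u^\flat$ be the pair formed by $u|_{\Mc}$ and by the part of $u|_{\Minf}$ in the
channels $j\ge N$. Let $\mathcal Q$ be the set of all $u^\flat$ with $u$ in the form
domain of $H$. Thus $\mathcal Q$ consists of the pairs of finite energy (vanishing on
$\partial M$ in the Dirichlet case) whose traces on the mouth agree in the channels
$j\ge N$. The integral of $|\nabla u|^2+V|u|^2$ over the two pieces is a closed form
$q^\flat$ on $\mathcal Q$. Let $H^\flat$ be the associated self-adjoint operator.

Dropping the matching condition gives the direct sum of an operator with compact
resolvent and of an operator bounded below by $\tau_N$. By the min-max principle,
$\sigma_{\rm ess}(H^\flat)\subset[\tau_N,\infty)$. With $\gamma_j$ computed from the
side of $\Mc$, the symmetric matrix
$$
A_{jk}(z):=\gamma_j(H^\flat-z)^{-1}\gamma_k^*,\quad j,k<N,
$$
is therefore meromorphic on $\C\setminus[\tau_N,\infty)$.

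Let $u:=(H-z)^{-1}\gamma_k^*$ with $k<N$ and $z\in\C_+$. In the weak equation for $u$,
we integrate by parts in the channels $j<N$, where $u_j=G_{jk}\e^{-\kappa_jx}$. This
gives
$$
(q^\flat-z)(v,u^\flat)=\sum_{j<N}\overline{\gamma_jv}\,
\big(\delta_{jk}-\kappa_jG_{jk}\big),\quad v\in\mathcal Q.
$$
Hence $G_N=A(1-KG_N)$, that is, $(1+AK)G_N=A$. It follows that $(1+AK)(1-G_NK)=1$,
which proves (a).

(b) By (a), the matrix $G_N$ extends meromorphically from $\C_+$ across each interval
of $(-\infty,\tau_N)\setminus\T$. Let $\lambda$ lie in such an interval, and be neither
a pole of $A$ nor a zero of $\det(1+AK)$. Let $u$ be as in \eqref{def_S}, and write
$u_j=\alpha_j\e^{\kappa_jx}+\beta_j\e^{-\kappa_jx}$ for $j<N$, with
$\alpha_j=\delta_{jk}\xi_k^{-1/2}$. Green's formula gives
$(q^\flat-\lambda)(v,u^\flat)=\sum_{j<N}\overline{\gamma_jv}\,u_j'(0)$. Thus
$\alpha+\beta=AK(\alpha-\beta)$, that is, $\beta=(2G_NK-1)\alpha$. Since
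$S_{jk}=\xi_j^{1/2}\beta_j$, the claim follows.
\end{proof}

\subsection{Changing the signs of the momenta}

We can now show that the scalar function $\theta$ contains the whole scattering
matrix.

\begin{Proposition}[Recovery of the $S$-matrix]\label{prop_S}
Consider two systems with simple thresholds such that $\theta=\wt\theta$.
\begin{enumerate}
\item[(a)] The threshold of each coupled channel of $M$ belongs to $\wt\T$.
\item[(b)] Suppose that $\T=\wt\T$ and that all channels of $M$ are coupled. Then,
after a change of sign of some of the functions $\wt\phi_j$, one has
$G_{jk}=\wt G_{jk}$ for all $j,k\in\N$. In particular, $S=\wt S$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Let $t_0<t_1<\ldots$ be the elements of $\T\cup\wt\T$. In this proof we label the
channels of both systems by the position of their threshold in this list, so that
$\kappa_j=\sqrt{t_j-z}$. If $t_j\notin\T$, we insert a zero row and a zero column with
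index $j$ in $G$ and in $A$, and likewise for the second system. Fix $N$ with
$t_N>\max\{\tau_0,\wt\tau_0\}$, and apply Lemma \ref{lem_R} to the channels with
threshold less than $t_N$. The identity $G_N=(1+AK)^{-1}A$ is not affected by the
inserted zeros.

Let $\FF$ be the field of meromorphic functions on $\C\setminus[t_N,\infty)$, and let
$\KK:=\FF(\kappa_0,\ldots,\kappa_{N-1})$. We regard both as fields of meromorphic
functions on $\C_+$. A nonempty product of distinct factors $t_j-z$, $j<N$, has simple
zeros in $\C\setminus[t_N,\infty)$, so it is not a square in $\FF$. Therefore $\KK$ is
a Galois extension of $\FF$ of degree $2^N$. The monomials
$\kappa^J:=\prod_{j\in J}\kappa_j$, $J\subset\{0,\ldots,N-1\}$, form a basis of $\KK$
over $\FF$. The Galois group consists of the automorphisms $\rho_J$, where $\rho_J$
changes the sign of $\kappa_j$ exactly for $j\in J$. We write $\rho_j:=\rho_{\{j\}}$.

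Denote by $A_J$ the principal submatrices of $A$, and set
\begin{equation}\label{def_P}
P:=\det(1+AK)=\sum_J\det(A_J)\,\kappa^J\in\KK\setminus\{0\}.
\end{equation}
If $\Pi_J$ is the coordinate projection associated with $J$, then
$\rho_J(1+AK)=(1+AK)(1-2G_NK\Pi_J)$. Hence
\begin{equation}\label{minors}
\frac{\rho_JP}P=\det\big(\delta_{jk}-2G_{jk}\kappa_k\big)_{j,k\in J}.
\end{equation}

(ii) Let $R:=P/\wt P$, and let $J=\{0,\ldots,l\}$ with $l<N$. By Lemma
\ref{lem_R}.(b), the continuation of \eqref{minors} to the interval $(t_l,t_{l+1})$ is
$\det(-S(\lambda))$. By \eqref{def_theta}, the functions $\det S$ and $\det\wt S$ are
proportional on this interval. It follows by analytic continuation that $\rho_JR=cR$
for some $c\in\C$, and $c=\pm1$ because $\rho_J$ is an involution.

The $N$ automorphisms just considered generate the Galois group. So there are signs
$\chi_j$ such that $\rho_jR=\chi_jR$ for all $j<N$. Formula \eqref{minors} with
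$J=\{j\}$ and $J=\{j,k\}$ now gives
\begin{equation}\label{squares}
1-2\kappa_jG_{jj}=\chi_j\big(1-2\kappa_j\wt G_{jj}\big)\not\equiv0
\qquad\hbox{and}\qquad
G_{jk}^2=\chi_j\chi_k\,\wt G_{jk}^2\quad(j\ne k).
\end{equation}
The first identity shows that $\chi_j$ does not depend on $N$. Since $N$ can be taken
arbitrarily large, the second one proves (a).

(iii) We show that $\chi_j=1$ if the channel $j$ of $M$ is coupled. Take $k\ne j$ with
$G_{jk}\not\equiv0$, and $N>\max\{j,k\}$. By \eqref{squares}, one has
$\wt G_{jk}=\zeta\,G_{jk}$ for some $\zeta\in\{\pm1,\pm i\}$, and thus
$$
R=\zeta\,\frac{P\,G_{jk}}{\wt P\,\wt G_{jk}}\,.
$$
Now $PG_N={\rm adj}(1+AK)A$, where adj denotes the adjugate matrix. The $j$-th row of
${\rm adj}(1+AK)$ does not involve the $j$-th column of $1+AK$, which is the only
column containing $\kappa_j$. So $PG_{jk}$ is fixed by $\rho_j$. The same holds for
$\wt P\wt G_{jk}$, and hence for $R$.

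(iv) Under the hypotheses of (b), the element $R$ is therefore fixed by the Galois
group, so $R\in\FF$. Comparing the coefficients of $\kappa^\varnothing$ in
$P=R\wt P$ gives $R=1$. Then \eqref{def_P} shows that the symmetric matrices $A$ and
$\wt A$ have the same principal minors. By Lemma \ref{lem_minors}, applied over the
field $\FF$, there are signs $\epsilon_0,\ldots,\epsilon_{N-1}$ with
$\wt A_{jk}=\epsilon_j\epsilon_kA_{jk}$. Since $K$ is diagonal, it follows that
$\wt G_{jk}=\epsilon_j\epsilon_kG_{jk}$ for $j,k<N$. The signs may depend on $N$, but
the compactness of $\{\pm1\}^\N$ provides one sequence valid for all $j,k$. It remains
to replace $\wt\phi_j$ by $\epsilon_j\wt\phi_j$.
\end{proof}

\section{From the scattering matrix to the geometry}\label{sec_geo}

Proposition \ref{prop_S} identifies the two scattering matrices by means of the
unitary operator $\phi_j\mapsto\wt\phi_j$. This operator has no a priori reason to come
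from a map between the cross-sections. In this section we isolate the only obstruction
to this.

\subsection{Equidistant partitions}

In the following definition, $Z$ stands for one of the spaces $M$, $M\sqcup\wt M$,
$\Sigma$ or $\Sigma\sqcup\wt\Sigma$.

\begin{Definition}\label{def_equi}
An equidistant partition of $Z$ is an equivalence relation $\sim$, closed in
$Z\times Z$, with the following lifting property: if $p\sim p'$ and $d(p,q)<\infty$,
then there exists $q'\sim q$ with $d(p',q')\le d(p,q)$. For $Z=M$ or $Z=M\sqcup\wt M$,
we also require that equivalent points have the same depth. The partition is trivial
if its classes are points. The manifold $M$ is asymmetric if its only equidistant
partition is the trivial one.
\end{Definition}

The orbits of a compact group of depth-preserving isometries give an example. A
function which is constant on the classes will be called \emph{invariant}. The lifting
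property has two immediate consequences. First, the distance to a class is invariant.
Second, if $f$ is invariant, then so is its ascending slope
$$
|\nabla^+f|(p):=\limsup_{q\to p}\frac{\max\{f(q)-f(p),0\}}{d(p,q)}\,.
$$

\begin{Lemma}\label{lem_mouth}
\begin{enumerate}
\item[(a)] An equidistant partition of $M$ (or of $M\sqcup\wt M$) restricts on the
mouth to an equidistant partition of $\Sigma$ (or of $\Sigma\sqcup\wt\Sigma$). For
$x\ge0$, one has $(x,y)\sim(x,y')$ if and only if $y\sim y'$.
\item[(b)] An equidistant partition of $M$ which is trivial on $\Sigma$ is trivial.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $(x,y)\sim(x,y')$ and $x_1\ge0$. Then $(x_1,y)$ is equivalent to a point of
depth $-x_1$ at distance at most $|x-x_1|$ from $(x,y')$. The only such point is
$(x_1,y')$. This proves the second claim. The first one follows, because for large $x$
the distance in $M$ between two points of $\{x\}\times\Sigma$ is their distance in
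$\Sigma$.

(b) Let $W$ be the set of points whose class is a singleton. For $z\in W$, the function
$d(\,\cdot\,,z)$ is invariant, and it follows that $W$ is closed. Let $O$ be the
interior of $W\setminus\partial M$, which is nonempty by (a). Take
$z\in\overline O\setminus\partial M$ and a small strongly convex ball $B$ centred at
$z$. Since $z\in W$, the ball $B$ is a union of classes.

Let $p\sim p'$ be points of $B$. The functions $d(p,\,\cdot\,)$ and $d(p',\,\cdot\,)$
agree on $O\cap B$. At a point $q\in O\cap B$ different from $p$ and $p'$, they have
the same value $r$ and the same gradient $v$. So $p=\exp_q(-rv)=p'$, and $z\in O$. As
$M\setminus\partial M$ is connected and dense in $M$, we obtain $W=M$.
\end{proof}

\subsection{Transplantation}

We use the global form of Tataru's unique continuation theorem \cite{Tat95} (see also
\cite{KKL01}). It states that a solution of $(\partial_t^2+\Delta_M+V)u=0$ which
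vanishes on $(-r,r)\times O$, with $O\subset M$ open, also vanishes on
$\{(t,p)\mid d_O(p)+|t|<r\}$. It applies to solutions in $C\big(\R;\ltwo(M)\big)$,
since a mollification in $t$ makes them smooth in the interior.

\begin{Lemma}\label{lem_control}
Let $O\subset M$ be open and nonempty, and let $r>0$. The closed span of the vectors
$\cos\big(t\sqrt H\big)\psi$, with $\psi\in\ltwo(O)$ and $|t|<r$, is
$\ltwo(\{d_O<r\})$.
\end{Lemma}

\begin{proof}
The span is contained in $\ltwo(\{d_O<r\})$ by the finite speed of propagation. If $v$
is orthogonal to the span, then $\cos\big(t\sqrt H\big)v$ vanishes on
$(-r,r)\times O$. So $v=0$ on $\{d_O<r\}$ by Tataru's theorem.
\end{proof}

\begin{Proposition}[Common partition]\label{prop_trans}
Consider two systems such that $\tau_j=\wt\tau_j$ and $G_{jk}=\wt G_{jk}$ for all
$j,k$. Let $E:\ltwo(\Sigma)\to\ltwo(\wt\Sigma)$ be the unitary operator with
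$E\phi_j=\wt\phi_j$. Then there exist a unitary operator $U:\ltwo(M)\to\ltwo(\wt M)$
with $UH=\wt HU$, and an equidistant partition of $M\sqcup\wt M$, such that:
\begin{enumerate}
\item[(a)] each class meets both $M$ and $\wt M$,
\item[(b)] each invariant real function $f\in C_{\rm c}(M\sqcup\wt M)$ satisfies
$Uf|_MU^*=f|_{\wt M}$,
\item[(c)] a real function $f\in C(\Sigma\sqcup\wt\Sigma)$ is invariant if and only if
$Ef|_\Sigma E^*=f|_{\wt\Sigma}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) By \eqref{krein}, the operator $1\otimes E$ intertwines the compressions of the
two resolvents to the ends. So it intertwines the compressions of $\eta(H)$ and
$\eta(\wt H)$ for each bounded Borel function $\eta$. By Lemma \ref{lem_control}, the
subspaces $\ltwo(\Minf)$ and $\ltwo(\wt M_\infty)$ are cyclic. Therefore the formula
$$
U\eta(H)\psi:=\eta(\wt H)(1\otimes E)\psi,\quad\psi\in\ltwo(\Minf),
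$$
defines a unitary operator which satisfies $UH=\wt HU$ and is equal to $1\otimes E$ on
$\ltwo(\Minf)$.

(ii) Call an open set $O\subset M\sqcup\wt M$ \emph{compatible} if
$U\,\ltwo(O\cap M)=\ltwo(O\cap\wt M)$. A nonempty compatible set meets both manifolds.
Let $\A$ be the set of real continuous functions $f$ on $M\sqcup\wt M$ such that
$Uf|_MU^*=f|_{\wt M}$. Equivalently, all the sets $\{f<r\}$ are compatible. The set
$\A$ is an algebra, and it is stable under uniform limits and under composition with
continuous functions.

Lemma \ref{lem_control} shows that $d_O\in\A$ for each nonempty compatible set $O$.
The sets $\{b<r\}$ are compatible for $r\le0$ by (i), and then for $r>0$ by the same
lemma. So $b\in\A$.

(iii) Declare that $p\sim p'$ if $f(p)=f(p')$ for all $f\in\A$. This is a closed
equivalence relation which preserves the depth, and its classes are compact. Let $F$
be a class and let $\varepsilon>0$. The set
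$\{d_F\ge\varepsilon\}\cap\{|b-b(F)|\le1\}$ is compact. So, by adding to $(b-b(F))^2$
the squares of finitely many elements of $\A$ vanishing on $F$, we obtain $f\in\A$
such that
$$
F\subset O:=\{f<1\}\subset\{d_F<\varepsilon\}.
$$
Since $O$ is compatible, this proves (a). Moreover $d_O\in\A$ and
$|d_F-d_O|\le\varepsilon$, so $d_F\in\A$. If $p\sim p'$ and $F$ is the class of $q$,
we obtain $d_F(p')=d_F(p)\le d(p,q)$. This is the lifting property.

(iv) By the Stone-Weierstrass theorem, a continuous invariant function is a uniform
limit of elements of $\A$ on each compact set $\{b\ge-r\}$. Multiplying by a cutoff
function of $b$, we obtain (b). For (c), take a nonzero real function
$\chi\in C_{\rm c}\big((0,\infty)\big)$. By Lemma \ref{lem_mouth}.(a) and by (b), the
function $f$ is invariant if and only if $\chi\otimes f\in\A$. By (i), the latter is
equivalent to $Ef|_\Sigma E^*=f|_{\wt\Sigma}$.
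\end{proof}

\subsection{Uniqueness for asymmetric manifolds}

We draw two consequences of Proposition \ref{prop_trans}. The first one provides the
hypothesis needed in Proposition \ref{prop_S}.

\begin{Lemma}\label{lem_coupled}
If some channel of $M$ is not coupled, then $M$ has an equidistant partition for which
the mouth is a single class.
\end{Lemma}

\begin{proof}
If the channel $j$ is not coupled, the matrix $G$ does not change when $\phi_j$ is
replaced by $-\phi_j$. So Proposition \ref{prop_trans} applies to two copies of the
system, with $E=1-2\langle\phi_j,\,\cdot\,\rangle\phi_j$. Let
$C\subset\Sigma\sqcup\wt\Sigma$ be a class, and let $f$ and $\wt f$ be the restrictions
of $d_C$ to the two copies of $\Sigma$. Then $EfE=\wt f$. The multiplication operator
$\wt f-f$ has finite rank, so it is zero. Thus $f$ commutes with $E$, which means that
$f\phi_j$ is a multiple of $\phi_j$. Since $\Sigma$ is connected, $\phi_j$ is nonzero
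on a dense set. So $f$ is constant, hence zero, and $\Sigma\subset C$.
\end{proof}

\begin{Lemma}\label{lem_iso}
If the partition of Proposition \ref{prop_trans} is trivial on $\Sigma$, then the two
systems are isomorphic.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem_mouth}.(b), each $p\in\wt M$ is equivalent to exactly one point
$\Psi(p)\in M$. The map $\Psi$ is onto and preserves the depth. By the lifting
property, it is $1$-Lipschitz and maps each closed ball $\overline B(p,r)$ onto
$\overline B(\Psi(p),r)$.

The two manifolds have the same dimension, by Weyl's law for the thresholds. Let $k_t$
and $\wt k_t$ be the heat kernels of $H$ and $\wt H$ on the diagonal. For a real
function $f\in C_{\rm c}(M)$, the operators $f\e^{-tH}f$ and
$(f\circ\Psi)\e^{-t\wt H}(f\circ\Psi)$ are unitarily equivalent by Proposition
\ref{prop_trans}.(b). Taking traces gives
\begin{equation}\label{heat}
\int_Mf^2\,k_t=\int_{\wt M}(f\circ\Psi)^2\,\wt k_t,\quad t>0.
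\end{equation}
The leading term as $t\searrow0$ shows that the image under $\Psi$ of the volume
measure of $\wt M$ is the volume measure of $M$.

Suppose that $\Psi(p)=\Psi(p')=q$ with $p\ne p'$. For small $r$, the balls
$\overline B(p,r)$ and $\overline B(p',r)$ are disjoint. Each is mapped onto
$\overline B(q,r)$ by a $1$-Lipschitz map, so each has at least the volume of
$\overline B(q,r)$. This contradicts the preservation of the volume. Thus $\Psi$ is
bijective, and the lifting property shows that it preserves distances. By the
Myers-Steenrod theorem it is a Riemannian isometry. Finally, \eqref{heat} gives
$\wt k_t=k_t\circ\Psi$. The second heat coefficient at an interior point is
$\frac16{\rm Scal}-V$, so $\wt V=V\circ\Psi$.
\end{proof}

\begin{Theorem}[Uniqueness for asymmetric manifolds]\label{thm_asym}
Consider a system with simple thresholds such that $M$ is asymmetric. Then any system
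with the same thresholds, counted with multiplicity, and the same total time delay is
isomorphic to it.
\end{Theorem}

\begin{proof}
All channels of $M$ are coupled by Lemma \ref{lem_coupled}. By Proposition
\ref{prop_S}.(b) we may thus assume that $G=\wt G$. The partition of Proposition
\ref{prop_trans} restricts to an equidistant partition of $M$, which is trivial by
assumption. So Lemma \ref{lem_iso} applies.
\end{proof}

\begin{Remark}
Some hypothesis on the system is necessary. If $Z$ and $\wt Z$ are Milnor's isospectral
tori \cite{Mil64}, then $M\times Z$ and $M\times\wt Z$ have the same thresholds and the
same total time delay. They are not isometric if, for instance, $\Sigma$ is a round
sphere of dimension $n\ge2$.
\end{Remark}

\section{Generic manifolds}\label{sec_gen}

In this section $M$ has no boundary. We fix the smooth manifold $M=\Mc\cup\Minf$ and
the metric $h$. We denote by $\G$ the set of smooth metrics on $M$ which are equal to
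$\d x^2+h$ on $\Minf$, with the $C^\infty$ topology. Our goal is to show that the
asymmetric metrics form an open and dense subset of $\G$.

\begin{Lemma}\label{lem_open}
The set of asymmetric metrics is open in $\G$.
\end{Lemma}

\begin{proof}
Let $\iota$ be the injectivity radius of $(\Sigma,h)$. We first show that a nontrivial
equidistant partition of $\Sigma$ has a class of diameter at least $\iota/2$. Let
$\delta>0$ be the largest distance between equivalent points, attained at $y\sim y'$,
and suppose that $2\delta<\iota$. Extend the shortest geodesic from $y$ to $y'$ to a
point $z$ with $d(y,z)=2\delta$. Since $d(y',z)=\delta$, there is $z'\sim z$ with
$d(y,z')\le\delta$. One also has $d(z,z')\le\delta$, so $z'$ is the midpoint $y'$. Then
$y\sim z$, which contradicts the choice of $\delta$.

Now let $g_k\to g$, and suppose that each $g_k$ has a nontrivial equidistant partition
$\sim_k$. The distances $d_k$ and the depths $b_k$ converge locally uniformly to those
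of $g$. After passing to a subsequence, the graphs of $\sim_k$ converge in the sense of
Kuratowski to a closed relation $\sim$. This relation is reflexive and symmetric,
preserves the depth, and has the lifting property. By Lemma \ref{lem_mouth} and the
previous paragraph, it relates two distinct points of $\Sigma$.

It is also transitive. Indeed, let $p_k\sim_kq_k$ and $q_k'\sim_kr_k$, with $p_k\to p$,
$r_k\to r$ and $q_k,q_k'\to q$. The lifting property gives $r_k'\sim_kq_k$ with
$d_k(r_k,r_k')\le d_k(q_k',q_k)\to0$, so $p\sim r$. Thus $g$ is not asymmetric.
\end{proof}

For $y\in\Sigma$, let $\gamma_y$ be the unit speed geodesic which enters $\Mc$ at $y$
orthogonally to the mouth. Set $L:=\max b$. We denote by $\LL\subset\G$ the set of
metrics such that $b(\gamma_y(L))=L$ for all $y\in\Sigma$. For such a metric, each
$\gamma_y|_{[0,L]}$ is a shortest path from the end, so two of these geodesics cannot
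meet before time $L$.

\begin{Lemma}\label{lem_level}
\begin{enumerate}
\item[(a)] If $g$ has an equidistant partition for which the mouth is a single class,
then $g\in\LL$.
\item[(b)] The set $\LL$ is closed and has empty interior.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Some point of the mouth is at distance $L$ from a point of depth $L$. By the
lifting property, this holds for every $y\in\Sigma$. The corresponding path is a
shortest path from the end, so it is $\gamma_y$.

(b) The set $\LL$ is closed because $b$, $L$ and $\gamma_y$ depend continuously on $g$.
Suppose that $g$ is an interior point of $\LL$. We consider metrics
$g'=(1+\varepsilon\beta)g$, with $\beta\ge0$ smooth and supported in the interior of
$\Mc$. For small $\varepsilon>0$ they lie in the interior of $\LL$. The objects attached
to $g'$ carry a prime.

Let $b(p)=L$, and take first $\beta$ supported in a small ball $B(p,r)$, with
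$\beta(p)>0$. Then $b'(p)>L$. If a $g$-shortest path from a point $q$ to the end meets
$B(p,r)$ at $z$, then $d(q,z)=b(q)-b(z)<r$. So $b'=b\le L$ outside $B(p,2r)$. It
follows that $\gamma_y'(L')\in B(p,2r)$ for all $y$. Letting $\varepsilon\to0$ and then
$r\to0$, we obtain $\gamma_y(L)=p$. Thus, for each metric in the interior of $\LL$, all
the geodesics $\gamma_y$ meet for the first time at time $L$, at one common point.

Take now $\beta$ positive at $\gamma_{y_0}(L/2)$ for some $y_0$, with support so small
that it is missed by two of the other segments $\gamma_y|_{[0,L]}$. These two segments
are geodesics for $g'$. So $L'=L$, and the common point for $g'$ is again $p$. The path
$\gamma_{y_0}'|_{[0,L]}$ joins $y_0$ to $p$ and has $g'$-length $L$. Its $g$-length is
at most $L=b(p)$, so it is a reparametrisation of $\gamma_{y_0}|_{[0,L]}$. But the
latter has $g'$-length greater than $L$, which is a contradiction.
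\end{proof}

\begin{Theorem}[Generic uniqueness]\label{thm_generic}
The asymmetric metrics form an open and dense subset $\G_0$ of $\G$. Suppose moreover
that $\Delta_\Sigma$ has simple spectrum, and let $g\in\G_0$ and $V$ be arbitrary. Let
$\wt M$ be any connected manifold without boundary, compact apart from finitely many
cylindrical ends, with a smooth real potential vanishing on the ends. If the
thresholds, counted with multiplicity, and the total time delays of $M$ and $\wt M$
coincide, then the two systems are isomorphic.
\end{Theorem}

\begin{proof}
The multiplicity of the threshold $0$ is the number of ends, so $\wt\Sigma$ is
connected. In view of Theorem \ref{thm_asym} and Lemmas \ref{lem_open} and
\ref{lem_level}, it only remains to approximate a metric $g\notin\LL$ by asymmetric
metrics.

In normal coordinates near the mouth one has $g=\d s^2+h_s$, where $s=b$ and $h_s-h$
vanishes to infinite order at $s=0$. After an arbitrarily small change of $g$, we may
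therefore assume that $h_s=h$ for $s\in[0,s_1]$, with $s_1>0$. Using an embedding of
$\Sigma$ in a Euclidean space, choose a real function
$\varphi\in C^\infty_{\rm c}\big((0,s_1)\times\Sigma\big)$ such that the functions
$\varphi(s,\,\cdot\,)$ separate the points of $\Sigma$. Replace $g$ on this collar by
$$
\d s^2+\e^{2\varepsilon\varphi}h,
$$
with $\varepsilon>0$ small. Since $\LL$ is closed, the new metric is still outside
$\LL$. We show that it is asymmetric.

Consider an equidistant partition, and let $y\sim y'$ be points of $\Sigma$. As in Lemma
\ref{lem_mouth}.(a), two points of $\{s\}\times\Sigma$, $s<s_1$, are equivalent if and
only if their projections on $\Sigma$ are. By Lemma \ref{lem_level}.(a), there is a
class $C\subset\Sigma$ which does not contain $y$. The function $f(s,z):=-d_h(z,C)$,
with $d_h$ the distance of $(\Sigma,h)$, is invariant on the collar. Its ascending
slope at $(s,z)$ is $\e^{-\varepsilon\varphi(s,z)}$ for $z\notin C$. Hence
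$\varphi(s,y)=\varphi(s,y')$ for all $s$, and $y=y'$. The partition is thus trivial, by
Lemma \ref{lem_mouth}.(b).
\end{proof}

\section{Planar waveguides}\label{sec_planar}

By a \emph{planar waveguide} we mean a system in which $M$ is the closure of a
connected open subset of $\R^2$ with smooth boundary, endowed with the Euclidean
metric. Its end is a half-strip, and the compact part may have any finite number of
holes. The thresholds are automatically simple. We show in this section that no
genericity assumption is needed for these systems.

\subsection{Partitions of the mouth}

The statements of this subsection are invariant under dilations, so we assume that
$\Minf=[0,\infty)\times[0,\pi]$, with coordinates $(x,y)$ on $\R^2$.

\begin{Lemma}\label{lem_interval}
An equidistant partition of $[0,\pi]$ either has a single class, or consists of the
level sets of $\cos(my)$ for some integer $m\ge1$.
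\end{Lemma}

\begin{proof}
Let $C$ be the class of $0$, and assume that $a:=\max d_C>0$. By the lifting property,
each $y$ is equivalent to some $y'\le d_C(y)$. Since $d_C(y)=d_C(y')\le y'$, we have
$y'=d_C(y)$. So the classes are the level sets of $d_C$, and $d_C(y)=y$ on $[0,a]$.

Each point of $C$ is at distance $a$ from a point where $d_C=a$. It is therefore an
endpoint of a complementary interval of $C$ of length at least $a$, and $C$ is finite.
Moreover $|\nabla^+d_C|=1$ wherever $d_C<a$, since this holds on $[0,a)$. So all local
maxima of $d_C$ have height $a$. Hence $C=2a\Z\cap[0,\pi]$ and $\pi/a$ is an integer
$m$.
\end{proof}

We now fix an equidistant partition of $M$ and study the horizontal rays
$r_y(s):=(-s,y)$, $s\ge0$. For $y\in(0,\pi)$, let $\ell(y)\in(0,\infty)$ be the first
time at which $r_y$ meets $\partial M$. The function $\ell$ is lower semicontinuous.
Since $b\ge-x$ on $M$, one has $b(r_y(s))=s$ for $s\le\ell(y)$. We call $y$
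\emph{regular} if $r_y$ is transversal to $\partial M$ at time $\ell(y)$. By Sard's
theorem, almost every $y$ is regular. We shall use three facts.

\begin{enumerate}
\item[(F1)] One has $|\nabla^+b|=1$ at $r_y(s)$ for $s<\ell(y)$. If $y$ is regular, then
$|\nabla^+b|<1$ at $r_y(\ell(y))$. Indeed, $b=-x$ near that point, and the tangent
half-plane of $M$ does not contain the vector $(-1,0)$.
\item[(F2)] Let $y\sim y'$ with $y'\in(0,\pi)$, and let $q\in\Mc$ satisfy
$d(q,(0,y))=b(q)\le\ell(y')$. Then $q\sim r_{y'}(b(q))$. Indeed, $q$ is equivalent to a
point $q'$ with $d(q',(0,y'))\le b(q')$. The path from $(1,y')$ to $q'$ through
$(0,y')$ is then a shortest path, so it is straight as long as it stays in the
interior.
\item[(F3)] If $y\sim y'$ are both regular, then $\ell(y)=\ell(y')$. This follows from
(F1) and (F2), since $|\nabla^+b|$ is invariant.
\end{enumerate}

\begin{Lemma}\label{lem_fold}
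The partition induced on the mouth does not consist of the level sets of $\cos(my)$
with $m\ge3$.
\end{Lemma}

\begin{proof}
Suppose that it does, and set $c:=2\pi/m\in(0,\pi)$. Then $0\sim c$, and
$\eta\sim c\pm\eta$ for small $\eta>0$. By (F3),
\begin{equation}\label{hit}
\ell(\eta)=\ell(c+\eta)=\ell(c-\eta)\quad\hbox{for almost every small }\eta>0.
\end{equation}
Let $s_0\ge0$ be the largest number such that $r_0([0,s_0])\subset\partial M$. There are
$s_1>s_0$ and $\eta_0>0$ such that, in the box
$\{(-s,y)\mid0\le s\le s_1,~|y|\le\eta_0\}$, the set $M$ is given by $y\ge w(s)$. Here
$w$ is smooth, $|w|<\eta_0$, and $w$ vanishes on $[0,s_0]$ but on no larger interval.
In particular, $\ell(\eta)>s_0$ for small $\eta>0$.

(i) Assume that $\ell(c)\le s_0$. By (F2), the points $r_0(\ell(c))$ and $r_c(\ell(c))$
are equivalent. At the first one $|\nabla^+b|=1$, as one sees by moving along the wall
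and using $b\ge-x$. So, by (F1), the ray $r_c$ is tangent to $\partial M$ at time
$\ell(c)$. Near the point of contact, $\partial M$ is a graph $y=c+w_1(s)$, with
$w_1(\ell(c))=0$ and $w_1(s)\ne0$ for $s<\ell(c)$. For one choice of the sign and all
small $\eta>0$, this gives $\ell(c\pm\eta)<\ell(c)\le s_0$, in contradiction with
\eqref{hit}.

(ii) Assume that $\ell(c)>s_0$. We may take $s_1<\ell(c)$. By \eqref{hit} and lower
semicontinuity, $\ell(\eta)>s_1$ for almost every small $\eta>0$. So $w\le0$ on
$[0,s_1]$, and the open set
$$
O:=\big\{q=(-s,y)\mid s_0<s<s_1,~w(s)<y<0,~b(q)<s_1\big\}
$$
is nonempty. A shortest path from $q\in O$ to the mouth stays in $\{-x<s_1\}$. It must
therefore meet the segment $r_0([0,s_1])$, from which the shortest way to the mouth is
along $r_0$. Thus $d(q,(0,0))=b(q)$, and (F2) gives $q\sim r_c(b(q))$ for all $q\in O$.

Fix $q\in O$ and set $s:=b(q)$. For small $\eta>0$, the lifting property shows that
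$r_{c+\eta}(s)$ is equivalent to a point of $O$ of depth $s$, and hence to $r_c(s)$. By
the lifting property again, $(0,c+\eta)$ is equivalent to a point of the mouth at
distance at most $s$ from $r_c(s)$. The only such point is $(0,c)$. But
$c+\eta\not\sim c$, which is a contradiction.
\end{proof}

\begin{Lemma}\label{lem_total}
The mouth is not a single class.
\end{Lemma}

\begin{proof}
(i) Suppose that it is. By (F3), the function $\ell$ takes the same value $L$ at all
regular points. By (F2), each point of depth $s\in[0,L]$ is equivalent to $r_y(s)$,
with $y$ regular. By (F1), it follows that $|\nabla^+b|=1$ on $\{b<L\}$ and that
$|\nabla^+b|<1$ on $\{b=L\}$. The second property shows that no shortest path from the
end goes beyond depth $L$. So $L=\max b$.

For $b(z)>0$, let $\mathcal D(z)$ be the set of initial unit velocities of the shortest
paths from $z$ to the end. The properties of $\mathcal D$ which we need are collected in
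Lemma \ref{lem_paths}. If $0<b(z)<L$, the equality $|\nabla^+b|(z)=1$ and Lemma
\ref{lem_paths}.(b) give a unit vector $e$ in the tangent cone of $M$ at $z$ with
$-v\cdot e\ge1$ for all $v\in\mathcal D(z)$. Hence $\mathcal D(z)=\{-e\}$, and this
vector is tangent to $\partial M$ if $z\in\partial M$.

(ii) Let $\nu$ be the inner unit normal of $\partial M$, and set
$$
\Gamma_0:=\big\{z\in\partial M\mid b(z)=L,~\nu(z)\in\mathcal D(z)\big\}.
$$
This set is compact. It is nonempty, because $\partial M$ contains the segment
$\{-L\}\times[0,\pi]$. We show that it is open in $\partial M$.

Let $z\in\Gamma_0$, and suppose that $\mathcal D(z)$ contains a vector $v\ne\nu(z)$. The
angle between $v$ and $\nu(z)$ is at most $\pi/2$. Join the two corresponding shortest
paths by an arc, contained in $M$, of a small circle centred at $z$. By Lemma
\ref{lem_paths}.(b), one has $b<L$ on this arc. So $\mathcal D$ is single-valued there,
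and it is continuous by Lemma \ref{lem_paths}.(a). As the radius tends to zero, its
values approach the finite set $\mathcal D(z)$ uniformly. However, they tend to
$\nu(z)$ at one endpoint and to $v$ at the other, which is impossible.

Thus $\mathcal D(z)=\{\nu(z)\}$. At boundary points $z'$ near $z$, the vectors of
$\mathcal D(z')$ are then not tangent to $\partial M$, so $b(z')=L$ by (i). Since $b$ is
constant on this piece of boundary, Lemma \ref{lem_paths}.(b) gives
$\mathcal D(z')=\{\nu(z')\}$. Hence $z'\in\Gamma_0$.

(iii) It follows that $\Gamma_0$ contains a compact connected component $\Gamma$ of
$\partial M$, and that $b=L-d_\Gamma$ near $\Gamma$. Since $M$ is connected and
unbounded, $\Gamma$ bounds a hole. Near a point where this hole is strictly convex, the
Hessian of $d_\Gamma$ has a positive eigenvalue. So the Hessian of $b$ has a negative
eigenvalue throughout a small disc in the interior of $M$. But Lemma
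\ref{lem_paths}.(c) implies that $b$ coincides with a convex function on some open
subset of this disc, which is a contradiction.
\end{proof}

\subsection{Uniqueness for planar waveguides}

The only nontrivial partition of the mouth left by the preceding lemmas is the one given
by the reflection in the axis of the end. We dispose of it by using the explicit form
of the transverse eigenfunctions.

\begin{Theorem}[Uniqueness for planar waveguides]\label{thm_planar}
Two planar waveguides with the same total time delay have the same boundary condition,
and there is a rigid motion of $\R^2$, possibly reversing the orientation, which maps
$\wt M$ onto $M$ and carries $\wt V$ to $V$.
\end{Theorem}

\begin{proof}
By Lemmas \ref{lem_coupled} and \ref{lem_total}, all channels of both waveguides are
coupled. Proposition \ref{prop_S}.(a), applied in both directions, gives $\T=\wt\T$. So
the two ends have the same width and the same boundary condition. After a common
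dilation, the width is $\pi$. We identify $\Sigma$ and $\wt\Sigma$ with $[0,\pi]$.

By Proposition \ref{prop_S}.(b), we can apply Proposition \ref{prop_trans} with an
operator $E$ which multiplies $\sin(jy)$, $j\ge1$ (Dirichlet case), or $\cos(jy)$,
$j\ge0$ (Neumann case), by a sign $\epsilon_j$. By Lemmas \ref{lem_interval},
\ref{lem_fold} and \ref{lem_total}, the partitions induced on $\Sigma$ and $\wt\Sigma$
consist of the level sets of $\cos(my)$ and $\cos(\wt my)$, with $m,\wt m\in\{1,2\}$.

Suppose that $m=\wt m=2$. Let $C\subset\Sigma\sqcup\wt\Sigma$ be the class containing
$\{0,\pi\}\subset\Sigma$. The invariant function $d_C$ takes the value $\pi/2$ on
$\Sigma$, hence also on $\wt\Sigma$. So $C\cap\wt\Sigma$ is either $\{0,\pi\}$ or
$\{\pi/2\}$. Proposition \ref{prop_trans}.(c), applied to $\cos(2d_C)$, gives
$$
E\cos(2y)E^*=\pm\cos(2y).
$$
The diagonal matrix element of $\cos(2y)$ with index $j=1$ is nonzero, so the sign is
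$+$. The matrix elements with indices $(j,j+2)$ are nonzero too, so
$\epsilon_{j+2}=\epsilon_j$. Up to a sign, $E$ is therefore the identity or the
reflection $y\mapsto\pi-y$. Then $E\cos(y)E^*=\pm\cos(y)$, and Proposition
\ref{prop_trans}.(c) shows that $\cos(y)$ is invariant on $\Sigma$. This contradicts
$m=2$.

So $m=1$ or $\wt m=1$, and the two systems are isomorphic by Lemma \ref{lem_iso}. An
isometry between connected open subsets of the Euclidean plane is the restriction of a
rigid motion, which concludes the proof.
\end{proof}

\begin{Remark}
The function $\theta$ is analytic between consecutive thresholds. So, in Theorems
\ref{thm_asym}, \ref{thm_generic} and \ref{thm_planar}, it is enough that the time delays
agree on a set having an accumulation point in each interval of
$\R\setminus(\T\cup\wt\T)$. We do not know whether the first interval above $\tau_0$,
where $S$ is a single reflection coefficient, suffices for a generic system.
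\end{Remark}

\section{Appendix}

We collect here two auxiliary results. The first one is classical (see for instance
\cite{ES80,RKT15}). We include a proof because we use it over a field of functions.

\begin{Lemma}\label{lem_minors}
Let $A$ and $\wt A$ be symmetric $N\times N$ matrices over a field of characteristic
zero, with the same principal minors. Then there are signs $\epsilon_j$ such that
$\wt A_{jk}=\epsilon_j\epsilon_kA_{jk}$ for all $j,k$.
\end{Lemma}

\begin{proof}
The minors of orders one and two give $\wt A_{jj}=A_{jj}$ and $\wt A_{jk}^2=A_{jk}^2$.
Consider the graph whose edges are the pairs $j\ne k$ with $A_{jk}\ne0$, and attach to
each edge the sign $\wt A_{jk}/A_{jk}$. Let $J$ be the vertex set of a cycle without
chords. Then $\det A_J$ is a polynomial in the $A_{jj}$ and the $A_{jk}^2$, plus
$2(-1)^{|J|-1}$ times the product of the entries along the cycle. So the product of the
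signs along such a cycle is $1$. By splitting along chords, the same holds for every
cycle. It remains to fix a root in each connected component, and to define $\epsilon_j$
as the product of the signs along any path from the root to $j$.
\end{proof}

The second result concerns a planar waveguide $M$ and the sets $\mathcal D(z)$ defined
in the proof of Lemma \ref{lem_total}.

\begin{Lemma}\label{lem_paths}
Let $z\in M$ with $b(z)>0$.
\begin{enumerate}
\item[(a)] The set $\mathcal D(z)$ is finite and nonempty. If $z_k\to z$,
$v_k\in\mathcal D(z_k)$ and $v_k\to v$, then $v\in\mathcal D(z)$.
\item[(b)] For $v\in\mathcal D(z)$, one has $b(q)\le b(z)-v\cdot(q-z)+o(|q-z|)$ as
$q\to z$ in $M$.
\item[(c)] If $z\notin\partial M$, then on a small disc centred at $z$ the function $b$
is the minimum of finitely many continuous convex functions.
\end{enumerate}
\end{Lemma}

\begin{proof}
Shortest paths in a smooth manifold with boundary are of class $C^1$, with a velocity
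which is uniformly Lipschitz on compact sets \cite{ABB87}. The Arzel\`a-Ascoli theorem
then gives the second claim of (a).

A flat surface with smooth boundary has nonpositive curvature in the sense of Alexandrov
\cite{ABB93}, so the universal cover of $M$ is a CAT(0) space \cite[II.4.1]{BH99}. Each
lift of $\Minf$ is closed, connected and locally convex, hence convex
\cite[II.4.14]{BH99}. The distance to it is thus a convex function, and it is attained
along a unique path \cite[II.2.4-II.2.5]{BH99}. Since the mouth is compact, a bounded set
meets only finitely many lifts. This proves (c) and the first claim of (a).

For (b), let $\gamma$ be a shortest path with initial velocity $v$, and set
$\varrho:=\Lambda|q-z|$ with $\Lambda\ge2$. Near $z$, the ratio of the intrinsic and
Euclidean distances tends to $1$. So
$$
b(q)\le b(z)-\varrho+d\big(q,\gamma(\varrho)\big)
\le b(z)-v\cdot(q-z)+\big(\Lambda^{-1}+o(1)\big)|q-z|.
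$$
Since $\Lambda$ is arbitrary, the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB87} S.~B. Alexander, I.~D. Berg and R.~L. Bishop. The Riemannian obstacle
problem. \emph{Illinois J. Math.} 31: 167--184, 1987.

\bibitem{ABB93} S.~B. Alexander, I.~D. Berg and R.~L. Bishop. Geometric curvature
bounds in Riemannian manifolds with boundary. \emph{Trans. Amer. Math. Soc.} 339:
703--716, 1993.

\bibitem{Bel13} M.~I. Belishev. A unitary invariant of a semi-bounded operator in
reconstruction of manifolds. \emph{J. Operator Theory} 69: 299--326, 2013.

\bibitem{BK92} M.~I. Belishev and Y.~V. Kurylev. To the reconstruction of a Riemannian
manifold via its spectral data (BC-method). \emph{Comm. Partial Differential Equations}
17: 767--804, 1992.

\bibitem{BH99} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive
curvature}. Springer, 1999.

\bibitem{BP01} R.~Brooks and P.~A. Perry. Isophasal scattering manifolds in two
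dimensions. \emph{Comm. Math. Phys.} 223: 465--474, 2001.

\bibitem{Ch95} T.~Christiansen. Scattering theory for manifolds with asymptotically
cylindrical ends. \emph{J. Funct. Anal.} 131: 499--530, 1995.

\bibitem{Ch02} T.~Christiansen. Some upper bounds on the number of resonances for
manifolds with infinite cylindrical ends. \emph{Ann. Henri Poincar\'e} 3: 895--920, 2002.

\bibitem{Ch09} T.~Christiansen. Sojourn times, manifolds with infinite cylindrical
ends, and an inverse problem for planar waveguides. \emph{J. Anal. Math.} 107: 79--106,
2009.

\bibitem{CZ95} T.~Christiansen and M.~Zworski. Spectral asymptotics for manifolds with
cylindrical ends. \emph{Ann. Inst. Fourier} 45: 251--263, 1995.

\bibitem{ES80} G.~M. Engel and H.~Schneider. Matrices diagonally similar to a symmetric
matrix. \emph{Linear Algebra Appl.} 29: 131--138, 1980.

\bibitem{GWW92} C.~Gordon, D.~Webb and S.~Wolpert. Isospectral plane domains and
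surfaces via Riemannian orbifolds. \emph{Invent. Math.} 110: 1--22, 1992.

\bibitem{Gui89} L.~Guillop\'e. Th\'eorie spectrale de quelques vari\'et\'es \`a bouts.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 22: 137--160, 1989.

\bibitem{HZ99} A.~Hassell and S.~Zelditch. Determinants of Laplacians in exterior
domains. \emph{Internat. Math. Res. Notices} 1999(18): 971--1004, 1999.

\bibitem{HZ22} H.~Hezari and S.~Zelditch. One can hear the shape of ellipses of small
eccentricity. \emph{Ann. of Math.} 196: 1083--1134, 2022.

\bibitem{IKL10} H.~Isozaki, Y.~Kurylev and M.~Lassas. Forward and inverse scattering on
manifolds with asymptotically cylindrical ends. \emph{J. Funct. Anal.} 258: 2060--2118,
2010.

\bibitem{Kac66} M.~Kac. Can one hear the shape of a drum? \emph{Amer. Math. Monthly}
73(4, part II): 1--23, 1966.

\bibitem{KKL01} A.~Katchalov, Y.~Kurylev and M.~Lassas. \emph{Inverse boundary spectral
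problems}. Chapman \& Hall/CRC, 2001.

\bibitem{LC60} K.~J. Le Couteur. The structure of a non-relativistic $S$-matrix.
\emph{Proc. Roy. Soc. London Ser. A} 256: 115--127, 1960.

\bibitem{Mel95} R.~B. Melrose. \emph{Geometric scattering theory}. Cambridge University
Press, 1995.

\bibitem{Mil64} J.~Milnor. Eigenvalues of the Laplace operator on certain manifolds.
\emph{Proc. Nat. Acad. Sci. U.S.A.} 51: 542, 1964.

\bibitem{New61} R.~G. Newton. Structure of the many-channel $S$ matrix. \emph{J. Math.
Phys.} 2: 188--197, 1961.

\bibitem{Par95} L.~B. Parnovski. Spectral asymptotics of the Laplace operator on
manifolds with cylindrical ends. \emph{Internat. J. Math.} 6: 911--920, 1995.

\bibitem{RT13} S.~Richard and R.~Tiedra de Aldecoa. Spectral analysis and
time-dependent scattering theory on manifolds with asymptotically cylindrical ends.
\emph{Rev. Math. Phys.} 25: 1350003, 2013. arXiv:1108.5018.

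\bibitem{RKT15} J.~Rising, A.~Kulesza and B.~Taskar. An efficient algorithm for the
symmetric principal minor assignment problem. \emph{Linear Algebra Appl.} 473:
126--144, 2015.

\bibitem{Tat95} D.~Tataru. Unique continuation for solutions to PDE's; between
H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential
Equations} 20: 855--884, 1995.

\bibitem{Uhl76} K.~Uhlenbeck. Generic properties of eigenfunctions. \emph{Amer. J.
Math.} 98: 1059--1078, 1976.

\bibitem{WE47} E.~P. Wigner and L.~Eisenbud. Higher angular momenta and long range
interaction in resonance reactions. \emph{Phys. Rev.} 72: 29--41, 1947.

\bibitem{Zel09} S.~Zelditch. Inverse spectral problem for analytic domains, II:
$\Z_2$-symmetric domains. \emph{Ann. of Math.} 170: 205--269, 2009.

\end{thebibliography}

\end{document}
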